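\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\la}{\lambda}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\proof}{\noindent\textbf{Proof:}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Large deviations via spectral encoding:\\ the currents of the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ballistic macroscopic fluctuation theory predicts the probability that a deterministic many-body system transports an atypical amount of its conserved quantities. We prove its large deviation principle for the infinite Toda lattice in thermal equilibrium, at every temperature and pressure. The time-integrated currents and the displacement of a particle have an explicit joint rate function, the sum of a relative entropy and of a term due to an outlying eigenvalue. We also obtain the joint large deviations at any finite number of space-time points. The proof adapts the approach of Gamboa, Nagel and Rouault to sum rules, in which a random Jacobi matrix is encoded both by its coefficients and by decoupled spectral data. It gives an exact representation of the equilibrium dynamics by two conditioned Poisson processes.
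\end{abstract}

\section{Introduction}

The Toda lattice is a chain of particles with exponential interaction between neighbours. Its state is a Jacobi matrix, the Lax matrix, and its conserved quantities are the spectral statistics of this matrix. In thermal equilibrium the entries are independent, and the evolution adds no further randomness. During a long time $T$, an amount of order $T$ of each conserved quantity may cross a given bond. The problem considered here is to find the exponential cost of prescribed values of these amounts.

In physics this is the problem of full counting statistics. For integrable systems it was studied by Myers, Bhaseen, Harris and Doyon \cite{MBHD} and by Doyon and Myers \cite{DoM}. The ballistic macroscopic fluctuation theory of Doyon, Perfetto, Sasamoto and Yoshimura \cite{DPSY} proposes a general answer. A rare history should consist of a rare initial profile, paid for by its free energy and then carried along by generalized hydrodynamics. A formal treatment through a map to free particles is given in \cite{KUSD}, and the box-ball automaton is treated in \cite{KMP}. The difficulty in proving such a statement is that the dynamics must be controlled on exponentially unlikely initial data, without any local equilibrium.

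For the Toda lattice, two kinds of rigorous results are available. On the static side, Spohn \cite{Spo} related the Gibbs ensembles to log-gases at high temperature by letting the pressure vary linearly along the chain. Large Deviation Principles (LDPs) for the eigenvalue distribution of the Lax matrix were then proved by Guionnet and Memin \cite{GM} and by Grava, Guionnet, Kozlowski and Little \cite{GGKL}. On the dynamical side, Aggarwal established the asymptotic scattering relation \cite{Agg1} and, for small pressure, the effective velocities \cite{Agg2}. Aggarwal and Nicoletti obtained Gaussian fluctuations \cite{AN1} and a hydrodynamic limit \cite{AN2}. These dynamical results concern typical behaviour. To our knowledge, no LDP involving the time evolution was known.

Our starting point is the method by which Gamboa, Nagel and Rouault prove sum rules \cite{GNR1,GNR2}. They encode one random Jacobi matrix in two ways. In terms of the coefficients, its law is local. In terms of the spectral measure, it is a log-gas with weights that can be made independent. The log-gas deviates at a faster speed than the weights and can be frozen at its equilibrium measure. The rate function is then computed from the weights and the outliers alone.

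We apply this idea to a dynamical question. The Gibbs state and the currents are defined on the coefficient side, whereas the flow is linear on the spectral side. We find an encoding centred in the bulk of the chain, in which the spectral data split into two log-gases with independent weights, coupled in the limit only by a constraint. Freezing the log-gases leaves two Poisson processes (Theorem \ref{thm:encoding}). From this we deduce an LDP for all currents with an explicit rate function (Theorem \ref{thm:current}), and the space-time LDP of ballistic macroscopic fluctuation theory (Theorem \ref{thm:field}). Neither needs a condition on the temperature or the pressure. At time zero, the comparison of the two encodings gives a sum rule (Corollary \ref{cor:sumrule}).

Several other ingredients are borrowed. We use Moser's solution of the open chain \cite{Mos}, the Jacobian of Dumitriu and Edelman \cite{DE}, a two-sided version of Spohn's pressure ramp, and the particle-hole transformation of discrete determinantal ensembles (see \cite{BOO}). The appearance of Dirichlet processes as half-line spectral measures at high temperature \cite{NTT} is a one-sided antecedent of our encoding. Reading a macroscopic limit from the dominant terms of a tau function goes back to Lax and Levermore \cite{LL}, and to Deift and McLaughlin \cite{DM} for the Toda lattice. The fixed point form of generalized hydrodynamics that we arrive at is due to H\"ubner and Doyon \cite{HD}.

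We treat thermal equilibrium only. We make no claim about the flow equation for generating functions proposed in \cite{MBHD,DoM}.

\section{Notations and definitions}

\subsection{Tridiagonal representation}

The positions $q_k$ and momenta $b_k$, $k\in\Z$, evolve in the time $s$ by
\begin{equation}\label{toda}
\dot q_k=b_k,\qquad \dot b_k=a_{k-1}^2-a_k^2,\qquad a_k=e^{(q_k-q_{k+1})/2}.
\end{equation}
The Lax matrix $L$ is the Jacobi matrix with $L_{kk}=b_k$ and $L_{k,k+1}=L_{k+1,k}=a_k$. Define a probability measure $\rho_k$ and a signed measure $j_k$ by
\[
\int f\diff\rho_k=f(L)_{kk},\qquad \int f\diff j_k=a_kf(L)_{k,k+1}.
\]
The conservation laws of the lattice read $\dot\rho_k=j_{k-1}-j_k$. The associated height function is the signed measure
\begin{equation}\label{height}
H_k(s)=\sum_{i=1}^k\rho_i(s)-\int_0^sj_0(s')\diff s',
\end{equation}
where $\sum_{i=1}^k$ means $-\sum_{i=k+1}^0$ if $k<0$. It has mass $k$. The integrals of $\la$ and $\la^2/2$ against $-H_0(s)$ are the momentum and the energy that cross the bond $(0,1)$ up to time $s$.

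\subsection{Randomization}\label{sec:random}

Fix an inverse temperature $\beta>0$ and a pressure parameter $P>0$. In thermal equilibrium the $a_k,b_k$ are independent, $b_k$ is centred Gaussian with variance $1/\beta$, and $a_k^2$ has the Gamma distribution with shape $P$ and rate $\beta$. There is a random solution of \eqref{toda} having this distribution at every time, see \cite{LLL,Agg1}. Its law is denoted by $\PP$.

By \eqref{toda} and stationarity, every moment of $\sup_{|s|\le s_0}(a_k+|b_k|)$ is bounded uniformly in $k$. Almost surely this supremum is therefore $O(|k|^\varepsilon)$ for all $\varepsilon,s_0>0$. By Carleman's criterion $L(s)$ is essentially self-adjoint for all $s$, and \eqref{height} is well defined.

Let $\M$ be the space of signed measures with $\int(1+\la^2)\diff|\nu|<\infty$, with the norm
\[
\|\nu\|=\sup\Big\{\int f\diff\nu:\ |f(0)|\le1,\ f\text{ is $1$-Lipschitz}\Big\}.
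\]
It is separable. Vague convergence together with a uniform bound on $\int(1+\la^2)\diff|\nu|$ implies convergence in $\M$. For $(x,t)\in\R^2$, set $k=\lfloor xT\rfloor$, $s=tT$ and
\[
\nu_T=\nu_T(x,t)=\frac{H_k(s)}T,\qquad d_T=\frac{q_{k+1}(s)-q_1(0)}T,\qquad e_T=\frac12\int\la^2\diff\nu_T .
\]

\subsection{The equilibrium measure}

Consider the log-gas on $\R^m$ with density proportional to
\begin{equation}\label{gas}
\prod_{i<j}|\la_i-\la_j|^{2P/m}\prod_ie^{-\beta\la_i^2/2}.
\end{equation}
As $m\to\infty$, its empirical measure converges weakly in probability to the measure with density $n/P$, where
\[
n(\la)=\Gamma(P)\sqrt{\frac\beta{2\pi}}\;e^{-\beta\la^2/2}\,\Big|\int_0^\infty u^{P-1}e^{\mathrm i\sqrt\beta\la u-u^2/2}\diff u\Big|^{-2},
\]
see \cite{ABG,DS,BGP}. In particular $\int n=P$. We shall use the bounds
\begin{equation}\label{nbounds}
c\,e^{-\beta\la^2/2}\le n(\la)\le C(1+|\la|)^{2P}e^{-\beta\la^2/2}.
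\end{equation}
Here and below $c,C$ are positive constants which may change from line to line. The lower bound is clear from the formula. The upper bound holds, uniformly in $m$, for the conditional density of $\la_1$ in \eqref{gas} given the other points, and so it holds in the limit. Indeed, $|\la-\la_j|\le(1+|\la|)(1+|\la_j|)$, and Jensen's inequality on $[-1,1]$ shows that the normalizing constant is at least $c\prod_{j\ge2}(1+|\la_j|)^{2P/m}$.

We identify absolutely continuous measures with their densities. Let $\D$ be the vector space of integrable functions $\nu$ with $\int|\nu|(\la^2+\log^+|\nu|)\diff\la<\infty$. For $\nu\in\D$ the potential
\[
U\nu(\la)=\int\log|\la-\la'|\,\nu(\la')\diff\la'
\]
converges absolutely for every $\la$ and is $O(\log(2+|\la|))$. This follows from the inequality $a\log(1/r)\le2a\log^+a+2r^{-1/2}$, valid for $a\geq0$ and $0<r<1$.

\section{Large deviation results}

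The definition of an LDP and the entropy inequalities that we use are recalled in the appendix. For nonnegative functions $f,g$ on $\R$ or on $\R^2$, set
\[
\K(f\,|\,g)=\int\Big(f\log\frac fg-f+g\Big).
\]
The integrand is $g$ where $f=0$, and $+\infty$ where $f>0=g$.

\subsection{Current LDP}

Our main result describes the joint deviations of the currents, the displacement and the energy along any ray in space-time.

\begin{thm}\label{thm:current}
Let $\beta,P>0$, $x\in\R$ and $t>0$. Under $\PP$, the family $(\nu_T,d_T,e_T)$ satisfies the LDP in $\M\times\R^2$ with speed $T$ and good rate function
\[
\I(\nu,d,e)=\K\big(|\nu|\;\big|\;n|X|\big)+\beta\,\Big|e-\frac12\int\la^2\nu(\la)\diff\la\Big|,
\]
where
\begin{equation}\label{defX}
X(\la)=d-t\la+2U\nu(\la),
\end{equation}
provided that $\nu\in\D$, $\int\nu=x$ and $\nu X\ge0$ almost everywhere. In all other cases $\I=+\infty$.
\end{thm}

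\begin{rem}
\begin{enumerate}
\item Like the spectral rate function of \cite{GNR2}, $\I$ has an entropy part and an outlier part. The latter is the cost of one eigenvalue of order $\sqrt T$. It makes the rate function of the energy current alone $\beta$-Lipschitz.
\item Take $x=0$. Contracting onto $d$ gives the LDP for a tagged particle. Setting $\nu=0$ and using that $n$ is even gives the cost of blocking a bond:
\[
\lim_{\varepsilon\to0}\limsup_{T\to\infty}\frac1T\log\PP\big(\|H_0(T)\|<\varepsilon T\big)=-\int|\la|\,n(\la)\diff\la ,
\]
and the same holds with $\liminf$.
\end{enumerate}
\end{rem}

\subsection{Space-time LDP}

For a nonnegative function $\pi(y,\la)$ on $\R^2$ let $\HH(\pi)=\K(\pi\,|\,n)$, where $n$ is viewed as a function on $\R^2$ not depending on $y$. Given $(x,t)$, consider the following problem for $(\nu,d)\in\D\times\R$, with $X$ as in \eqref{defX}:
\begin{equation}\label{fixed}
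\nu(\la)=\int_0^{X(\la)}\pi(y,\la)\diff y\quad\text{for a.e. }\la,\qquad\int\nu=x .
\end{equation}

\begin{thm}\label{thm:field}
Let $\beta,P>0$. If $\HH(\pi)<\infty$, then \eqref{fixed} has a solution for every $(x,t)\in\R^2$, and its component $\nu=:\Phi_{x,t}(\pi)$ is unique. For any points $(x_l,t_l)$, $1\le l\le N$, the family $(\nu_T(x_l,t_l))_{l\le N}$ satisfies under $\PP$ the LDP in $\M^N$ with speed $T$ and good rate function
\[
\I_N(\nu_1,\dots,\nu_N)=\inf\big\{\HH(\pi):\ \Phi_{x_l,t_l}(\pi)=\nu_l\text{ for all }l\big\}.
\]
\end{thm}

\begin{rem}
Equation \eqref{fixed} is generalized hydrodynamics in the integrated form of \cite{HD}. The function $\pi$ is the initial occupation function in free coordinates. Formally, $\rho=\partial_x\nu$ and $j=-\partial_t\nu$ satisfy the dressing relations
\[
\rho=\pi(X,\la)\,(\partial_xd+2U\rho),\qquad j=\pi(X,\la)\,(\la-\partial_td+2Uj).
\]
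In this sense Theorem \ref{thm:field} is the principle proposed in \cite{DPSY}. The differentiated form is not used below.
\end{rem}

\subsection{From LDPs to a sum rule}

Let $Q$ be a shift invariant law of the coefficients $(a_k,b_k)_{k\in\Z}$. Its density of states is $\int\rho_0\diff Q$. Let $\mathsf h(Q)$ be its relative entropy per site with respect to thermal equilibrium. The following identity belongs to the static theory, for which see \cite{GM,GGKL}.

\begin{cor}\label{cor:sumrule}
For every probability density $\rho\in\D$,
\[
\inf\big\{\mathsf h(Q):\ Q\text{ has density of states }\rho\big\}=\inf_d\,\K\big(\rho\;\big|\;n\,|d+2U\rho|\big),
\]
where $d$ ranges over the numbers such that $d+2U\rho\ge0$ holds $\rho$-almost everywhere.
\end{cor}

\proof For integer $T$ we have $\nu_T(1,0)=T^{-1}\sum_{k=1}^T\rho_k$. By Theorem \ref{thm:field}, this sequence satisfies an LDP in the weak topology. By Lemma \ref{lem:jensen} below, its rate at $\rho$ is the right hand side.

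On the other hand, the empirical field of the coefficients satisfies the process level LDP with good rate function $\mathsf h$, infinite at non-invariant laws \cite[Section 6.5.3]{DZ}. The empirical field and all invariant laws are carried by the set of sequences for which $\sum1/a_k$ diverges at both ends. On this set $\rho_0$ is weakly continuous in the coefficients, by strong resolvent convergence. The contraction principle gives a second LDP, with rate the left hand side. The two rate functions coincide. \qed

\section{Proof of the LDPs}

\subsection{Structure of the proof}

Theorems \ref{thm:current} and \ref{thm:field} are proved together, in the following steps.
\begin{itemize}
\item[(1)] We encode the whole evolution by a cloud of spectral points (Theorem \ref{thm:encoding}). At exponential scale its law can be compared with a Poisson law (Corollary \ref{cor:compare}).
\item[(2)] We show that, up to an arbitrarily large exponential cost, the cloud has no excess of distant or nearly coincident points (Lemma \ref{lem:regular}).
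\item[(3)] For such clouds, convergence of the empirical measure implies convergence of the currents to the solution of \eqref{fixed} (Theorem \ref{thm:limit}).
\item[(4)] The upper bound follows from exponential moments of the Poisson process, and the lower bound from a change of its intensity.
\end{itemize}
Theorems \ref{thm:encoding} and \ref{thm:limit} are proved in Sections \ref{sec:encoding} and \ref{sec:limit}.

\subsection{New encoding of the lattice}

A \emph{cloud} is a countable family of points $(y_i,\la_i)\in\R^2$ with distinct $\la_i$, each carrying a sign $\sigma_i=\pm1$. A finite set $A$ of indices has charge $\sigma(A)=\sum_{i\in A}\sigma_i$ and weight
\begin{equation}\label{weight}
W_s(A)=\prod_{i\in A}e^{-\sigma_i(y_i+s\la_i)}\prod_{\{i,j\}\subset A}|\la_i-\la_j|^{2\sigma_i\sigma_j}.
\end{equation}
Set $\tau_k(s)=\sum_{\sigma(A)=k}W_s(A)$. Let $\mathbf P_{k,s}$ be the probability $W_s/\tau_k(s)$ on sets of charge $k$. The positions and heights of the cloud are defined by
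\begin{equation}\label{cloudobs}
\begin{gathered}
q_{k+1}(s)=\log\frac{\tau_k(s)}{\tau_{k+1}(s)},\qquad H_k(s)=M_k(s)-M_0(0),\\
M_k(s)=\sum_i\sigma_i\,\mathbf P_{k,s}(i\in A)\,\delta_{\la_i}.
\end{gathered}
\end{equation}
For the random clouds below, the sums converge almost surely by Lemma \ref{lem:sums}. The family $(q_{k+1}(s)-q_1(0),H_k(s))_{k,s}$ will be called the \emph{observables}. It is unchanged by a common translation of the $y_i$. So is the event
\[
G=\{W_0(A)\le1\text{ for all $A$ of charge }0\}.
\]

Let $0=\xi_1^\pm<\xi_2^\pm<\cdots$ have exponential increments of rate $P$, and let $\la_i^\pm$ have density $n/P$. All increments and all $\la_i^\pm$ are independent. For $\ell\in\R$, let $\Q_\ell$ be the law of the cloud whose points of sign $\pm1$ are
\begin{equation}\label{Qell}
\big(\pm(\ell/2+\xi_i^\pm),\ \la_i^\pm\big),\qquad i\ge1.
\end{equation}
We call $\ell$ the gap. It may be negative. On $G$ we have $e^{-\ell}\le|\la_1^+-\la_1^-|^2$, so that by \eqref{nbounds}
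\begin{equation}\label{Gtail}
\Q_\ell(G)\le C\exp(-ce^{-\ell}).
\end{equation}

\begin{thm}\label{thm:encoding}
The measure $\mathbf 1_G\int_\R\Q_\ell\,e^{-P\ell}\diff\ell$ is finite and nonzero. After normalization, the observables of the cloud have the same finite dimensional distributions as those of the Toda lattice under $\PP$.
\end{thm}

Let $\Pi$ be the law of the Poisson process on $\R^2$ with intensity $n(\la)\diff y\diff\la$, with signs $\sigma_i=\operatorname{sgn}y_i$. Up to a translation in $y$,
\begin{equation}\label{Poisson}
\Pi=\int_0^\infty\Q_\ell\,P^2\ell e^{-P\ell}\diff\ell .
\end{equation}
To reach negative gaps we allow a \emph{fugacity} $h\ge0$, which multiplies $W_s(A)$ by $e^{h|A|}$. This amounts to replacing $y_i$ by $y_i-\sigma_ih$, and hence $\ell$ by $\ell-2h$. Let $Z_T$ be the random vector in Theorem \ref{thm:current} or in Theorem \ref{thm:field}. Let $Z_T^h$ be the same vector computed from a cloud with fugacity $h$.

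\begin{cor}\label{cor:compare}
For every Borel set $F$ and all $T\ge2$,
\[
cT^{-2}\,\Pi\big(Z^0_T\in F,\ G,\ \ell\le T^2\big)\le\PP(Z_T\in F)\le CT^{2P}\,\Pi\big(Z_T^{\log T}\in F\big)+Ce^{-cT^2}.
\]
\end{cor}

\proof The first inequality follows by comparing Theorem \ref{thm:encoding} with \eqref{Poisson}. For the second, let $h=\log T$. By \eqref{Gtail}, the gaps $\ell<1-2h$ contribute at most $Ce^{-cT^2}$. For the other gaps, $g=\ell+2h\ge1$ and $e^{-P\ell}\le T^{2P}ge^{-Pg}$. \qed

\subsection{Regular clouds}

In the rest of this section $\sigma_i=\operatorname{sgn}y_i$, and we write
\[
\bar y_i=\frac{|y_i|}T,\qquad\pi_T=\frac1T\sum_i\delta_{(y_i/T,\la_i)},\qquad\Omega_p=\{i:\ \bar y_i\le p(1+\la_i^2)\}.
\]
Given $K>0$ and a sequence $\delta_p\in(0,1)$ tending to $0$, a cloud is called \emph{regular} if the following conditions hold.
\begin{itemize}
\item[(R1)] $\sum_i(1+\la_i^2)\exp\big(-\bar y_i/(1+\la_i^2)\big)\le KT$.
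\item[(R2)] For every $i$, $\ D_i:=\sum_{j\ne i}\log^+\big(e^{-\bar y_j}/|\la_i-\la_j|\big)\le KT+2\bar y_i$.
\item[(R3)] For every integer $p\ge1$, at most $T/p$ indices $i\in\Omega_p$ satisfy
\[
\sum_{j\in\Omega_p\setminus\{i\}}\log^+\frac{\delta_p}{|\la_i-\la_j|}>\frac Tp .
\]
\end{itemize}

\begin{lem}\label{lem:regular}
For every $\gamma>0$ there are $K$ and $(\delta_p)$ such that, for large $T$, the cloud is regular with $\Pi$-probability at least $1-e^{-\gamma T}$.
\end{lem}

\proof For $0\le z\le1$ and $u\ge0$ we have $e^{uz}-1\le ze^u$. By \eqref{laplace}, the exponential moment of order $\beta/4$ of the sum in (R1) is thus at most
\[
\exp\Big(2T\int(1+\la^2)e^{\beta(1+\la^2)/4}n(\la)\diff\la\Big)=e^{CT}.
\]
Next, $\int_{|r|<\omega}(\omega/|r|)^{1/2}\diff r=4\omega$. Mecke's formula and \eqref{laplace} give
\[
\mathbb E_\Pi\sum_ie^{D_i/2-\bar y_i}\le2PT\exp(8\|n\|_\infty T).
\]
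By Markov's inequality, (R1) and (R2) fail with probability at most $e^{-(\gamma+1)T}$ if $K$ is large.

Fix $p$. Choose $B$ such that $|\Omega_p|>BT$ has probability at most $e^{-(\gamma+p)T}$. Given $|\Omega_p|\le BT$, label the points of $\Omega_p$ at random. Their coordinates $\la_i$ are then independent, with a bounded density proportional to $(1+\la^2)n$. If the sum in (R3) exceeds $T/p$, then its part over $j<i$ or its part over $j>i$ exceeds $T/2p$. Conditionally on $(\la_j)_{j<i}$, the first part has mean at most $CBT\delta_p$. It therefore exceeds $T/2p$ with conditional probability at most $CBp\delta_p$. We take a union bound over sets of indices, and argue in the reverse order for the second part. If $CBp\delta_p<1$, this shows that the condition for $p$ fails with probability at most
\[
e^{-(\gamma+p)T}+2\cdot2^{BT}(CBp\delta_p)^{T/2p}.
\]
For $\delta_p$ small this is at most $3e^{-(\gamma+p)T}$, for all $T\geq1$. It remains to sum over $p$. \qed

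We need two elementary facts about \eqref{fixed}.

\begin{lem}\label{lem:unique}
Two solutions of \eqref{fixed} have the same component $\nu$. In particular $\Phi_{0,0}(\pi)=0$.
\end{lem}

\proof Let $(\nu,d)$ and $(\nu',d')$ be solutions and put $\eta=\nu-\nu'$. Since $\pi\ge0$, we have $\eta\,(X-X')\ge0$. Since $\int\eta=0$, the Fourier formula for the logarithmic energy gives
\[
0\le\int\eta\,(X-X')=2\int\eta\,U\eta=-2\int_0^\infty|\hat\eta(u)|^2\,\frac{\diff u}u .
\]
Hence $\eta=0$. \qed

\begin{lem}\label{lem:jensen}
Let $\nu\in\D$ and let $X$ be a measurable real function. If $\nu(\la)=\int_{d_0}^{d_0+X(\la)}\pi(y,\la)\diff y$ for some constant $d_0$, then $\nu X\ge0$ and $\K(|\nu|\,|\,n|X|)\le\HH(\pi)$.

Conversely, suppose that $\nu X\ge0$ and $\K(|\nu|\,|\,n|X|)<\infty$, and set
\begin{equation}\label{optimal}
\pi(y,\la)=\begin{cases}\nu(\la)/X(\la)&\text{if $y$ is strictly between $0$ and $X(\la)$},\\ n(\la)&\text{otherwise.}\end{cases}
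\end{equation}
Then $\nu=\int_0^X\pi\diff y$ almost everywhere and $\HH(\pi)=\K(|\nu|\,|\,n|X|)$.
\end{lem}

\proof The first assertion is Jensen's inequality in the variable $y$. The second is a direct computation, since finiteness of $\K$ forces $\nu=0$ almost everywhere on $\{X=0\}$. \qed

The next statement is deterministic.

\begin{thm}\label{thm:limit}
Along a sequence $T\to\infty$, consider regular clouds, with fixed $K$ and $(\delta_p)$, and fugacities $0\le h\le\log T$. Suppose that $\pi_T\to\pi$ vaguely and $\HH(\pi)<\infty$. Fix $(x,t)$ and let $k=\lfloor xT\rfloor$, $s=tT$ and $\theta_i=\mathbf P_{k,s}(i\in A)$.
\begin{itemize}
\item[(a)] Problem \eqref{fixed} has a solution, and $M_k(s)/T\to\Phi_{x,t}(\pi)$ in $\M$. The sequence $q_{k+1}(s)/T$ is bounded. For each of its limit points $d$, the pair $(\Phi_{x,t}(\pi),d)$ solves \eqref{fixed}.
\item[(b)] For some $C$, the sum of $\theta_i(1+\la_i^2)$ over the indices with $\bar y_i>C(1+|\la_i|)$ tends to $0$.
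\item[(c)] If $t>0$ and $i=i(T)$ is such that $\bar y_i$ is bounded and $\sigma_i\la_i\to-\infty$, then $\theta_i\to1$.
\end{itemize}
\end{thm}

We always apply this theorem both at $(x,t)$ and at $(0,0)$. Let $\theta_i^0$ be the probabilities at $(0,0)$. Then $\nu_T\to\Phi_{x,t}(\pi)$, and
\begin{equation}\label{energy}
e_T=\frac1T\sum_i\sigma_i(\theta_i-\theta_i^0)\frac{\la_i^2}2,\qquad|\theta_i-\theta_i^0|\le1 .
\end{equation}
Put $g_M(y,\la)=\frac12\la^2\,\mathbf 1\{|\la|>M,\ |y|\le\la^2\}$. By (b), for $M$ large, the terms of \eqref{energy} with $|\la_i|>M$ and $\bar y_i>\la_i^2$ have an absolute sum tending to $0$. The other terms with $|\la_i|>M$ are bounded in absolute value by $g_M(y_i/T,\la_i)/T$.

\subsection{Proof of the upper bound}

We prove a stronger statement, which also gives the compactness of the level sets. In it, $\mathcal J$ stands for $\I$ or $\I_N$, according to the meaning of $Z_T$.

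\begin{lem}\label{lem:select}
Suppose that $\PP(Z_T\in F_T)\ge e^{-(\gamma+o(1))T}$ along a sequence $T\to\infty$, for Borel sets $F_T$ and some $\gamma<\infty$. Then, along a subsequence, there are $z_T\in F_T$ converging to a point $z$ with $\mathcal J(z)\le\gamma$.
\end{lem}

\proof Let $h=\log T$. By Corollary \ref{cor:compare}, $\Pi(Z_T^h\in F_T)\ge e^{-\gamma_TT}$ with $\gamma_T\to\gamma$. Enumerate the functions $\psi=\varphi+ug_M$, where $\varphi$ runs through a countable dense subset of $C_c(\R^2)$, $u\in[0,\beta)$ is rational and $M\in\mathbb N$. By \eqref{nbounds}, $\Lambda(\psi)=\iint(e^\psi-1)n\diff y\diff\la$ is finite. By \eqref{laplace},
\[
\Pi\big(\pi_T(\psi)>\Lambda(\psi)+\gamma_T+T^{-1/2}\big)\le e^{-\gamma_TT-\sqrt T}.
\]
We remove the first $\lfloor T\rfloor$ of these events. We also remove the irregular clouds, using Lemma \ref{lem:regular} with $\gamma+1$. For large $T$ some cloud with $z_T:=Z_T^h\in F_T$ remains, and we choose one.

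By (R1), $\pi_T$ converges vaguely along a subsequence to some $\pi$. Let
\[
\mathcal E=\lim_{M\to\infty}\limsup_{T}\pi_T(g_M).
\]
Then $\pi(\varphi)+u\mathcal E\le\Lambda(\varphi+ug_M)+\gamma$. Let $M\to\infty$, then $u\uparrow\beta$, and optimize in $\varphi$ using \eqref{dual}. We obtain
\begin{equation}\label{budget}
\HH(\pi)+\beta\mathcal E\le\gamma .
\end{equation}
Theorem \ref{thm:limit} applies, and settles the case $\mathcal J=\I_N$.

For $\mathcal J=\I$, let $\nu=\Phi_{x,t}(\pi)$. Along a further subsequence, $q_{k+1}(s)/T\to d_1$ and $q_1(0)/T\to d_0$, so that $d_T\to d=d_1-d_0$. Equation \eqref{fixed} at the origin reads $\int_0^{d_0}\pi\diff y=0$. Equation \eqref{fixed} at $(x,t)$ therefore becomes
\[
\nu(\la)=\int_{d_0}^{d_0+X(\la)}\pi(y,\la)\diff y,\qquad X=d-t\la+2U\nu .
\]
By Lemma \ref{lem:jensen}, $\nu X\ge0$ and $\K(|\nu|\,|\,n|X|)\le\HH(\pi)$. Finally, split $\la^2/2$ with a compactly supported Lipschitz cutoff equal to $1$ on $[-M,M]$. The remarks after \eqref{energy} show that $e_T$ is bounded, and that each limit point $e$ satisfies $|e-\frac12\int\la^2\nu|\le\mathcal E$. With \eqref{budget}, this gives $\I(\nu,d,e)\le\gamma$. \qed

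Taking $F_T=F$ closed proves the upper bound in both theorems.

\subsection{Proof of the lower bound}

Fix $\pi$ with $\HH(\pi)<\infty$, and a real number $\mathcal E$. Let $\widetilde\Pi_T$ be the law of the Poisson process with intensity
\[
\min\big(\pi(y/T,\la),\,Tn(\la)\big)\,\mathbf 1\{|y|>\sqrt T\}\diff y\diff\la ,
\]
modified as follows if $\mathcal E\ne0$. Let $\sigma=\operatorname{sgn}\mathcal E$ and $v=\sqrt{2|\mathcal E|T}$. The content of the cell
\[
\{T\le\sigma y\le2T,\quad v\le-\sigma\la\le v+1\}
\]
is replaced by one independent point with density proportional to $n(\la)$. We call this point the outlier. By \eqref{nbounds}, the $\Pi$-probability that the cell contains exactly one point is $e^{-\beta|\mathcal E|T+o(T)}$. Truncation at $Tn$ does not increase the entropy, and emptying the strip $|y|\le\sqrt T$ costs $2P\sqrt T$. Hence
\begin{equation}\label{cost}
\operatorname{Ent}(\widetilde\Pi_T\,|\,\Pi)\le T\big(\HH(\pi)+\beta|\mathcal E|\big)+o(T).
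\end{equation}

Fix $\varepsilon\in(0,1/3)$. Under $\widetilde\Pi_T$ we have the following properties for large $T$.
\begin{itemize}
\item[(i)] With probability at least $1-\varepsilon$, the cloud is regular and $\ell\le T^2$. This follows from \eqref{cost} and \eqref{entineq}, using \eqref{Poisson} and Lemma \ref{lem:regular} with $\gamma$ large.
\item[(ii)] $\pi_T\to\pi$ vaguely in probability. Indeed, for $\varphi\in C_c(\R^2)$ the mean of $\pi_T(\varphi)$ tends to $\pi(\varphi)$, and its variance is $O(1/T)$.
\item[(iii)] With probability tending to $1$,
\[
\sum_{\sigma_i=1,\ \sigma_j=-1}\frac{e^{-|y_i|-|y_j|}}{|\la_i-\la_j|^2}\le\frac1T .
\]
Indeed, the sum of the fourth roots of these terms has mean $O(T^2e^{-\sqrt T/2})$. By \eqref{hadamard} below, with $h=0$, we then have $\tau_0(0)\le e^{1/T}$. The empty set has weight $1$, so $G$ holds and $\sup_i\theta_i^0\to0$.
\item[(iv)] Let $\pi_T'$ be $\pi_T$ without the outlier. The mean of $\pi'_T(g_M)$ is at most $\pi(g_M)$, which is finite by \eqref{young} and tends to $0$ as $M\to\infty$. Choose $M_p\to\infty$ with $\pi(g_{M_p})\le\varepsilon4^{-p}$. With probability at least $1-\varepsilon$, $\pi_T'(g_{M_p})\le2^{-p}$ for all $p\ge1$.
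\end{itemize}
Let $E_T$ be the intersection of these events. In (ii) we require the distance from $\pi_T$ to $\pi$, in a metric for the vague topology, to be at most $\varepsilon_T$, where $\varepsilon_T\to0$ slowly. Then $\widetilde\Pi_T(E_T)\ge1-3\varepsilon$ for large $T$, and \eqref{entineq} gives
\begin{equation}\label{lower}
\liminf_{T\to\infty}\frac1T\log\Pi(E_T)\ge-\frac{\HH(\pi)+\beta|\mathcal E|}{1-3\varepsilon}.
\end{equation}
Theorem \ref{thm:limit}, with $h=0$, applies to every sequence of clouds chosen in the sets $E_T$. In particular $\Phi_{x,t}(\pi)$ exists for all $(x,t)$.

Suppose that $Z_T^0\to z$ along every such sequence. Then, for any neighbourhood $O$ of $z$, we have $E_T\subset\{Z^0_T\in O\}\cap G\cap\{\ell\le T^2\}$ for large $T$. Corollary \ref{cor:compare} and \eqref{lower}, with $\varepsilon\to0$, give
\begin{equation}\label{lower2}
\liminf_{T\to\infty}\frac1T\log\PP(Z_T\in O)\ge-\HH(\pi)-\beta|\mathcal E| .
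\end{equation}
With $\mathcal E=0$ and $z=(\Phi_{x_l,t_l}(\pi))_l$, this is the lower bound of Theorem \ref{thm:field}.

For Theorem \ref{thm:current}, let $z=(\nu,d,e)$ have finite rate. Take $\pi$ as in \eqref{optimal} and $\mathcal E=e-\frac12\int\la^2\nu$. The right hand side of \eqref{lower2} is then $-\I(z)$, and it remains to check that $Z_T^0\to z$.

The pair $(\nu,d)$ solves \eqref{fixed}, so $\nu_T\to\nu$. Let $d_1$ and $d_0$ be limit points of $q_{k+1}(s)/T$ and $q_1(0)/T$. By Theorem \ref{thm:limit}(a),
\[
\int_{X(\la)}^{X(\la)+d_1-d}\pi(y,\la)\diff y=0=\int_0^{d_0}\pi(y,\la)\diff y\qquad\text{for a.e. }\la .
\]
Since $t>0$, we have $X(\la)\to\mp\infty$ as $\la\to\pm\infty$. Where $X>0$, $\pi$ is positive above $X$ and below $0$. Where $X<0$, it is positive below $X$ and above $0$. This forces $d_1=d$ and $d_0=0$, so that $d_T\to d$.

By Theorem \ref{thm:limit}(c) and (iii), the outlier contributes $\mathcal E+o(1)$ to \eqref{energy}. By (iv) and the remarks after \eqref{energy}, the other points contribute $\frac12\int\la^2\nu+o(1)$. Hence $e_T\to e$, and the lower bound is proved.

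Finally, let $(z_p)$ be a sequence with $\mathcal J(z_p)\le\gamma$. By the lower bound, there are $T_p\to\infty$ such that $Z_{T_p}$ is within $1/p$ of $z_p$ with probability at least $e^{-(\gamma+1/p)T_p}$. By Lemma \ref{lem:select}, a subsequence of $(z_p)$ converges to a point with $\mathcal J\le\gamma$. The level sets are thus compact, and Theorems \ref{thm:current} and \ref{thm:field} follow. \qed

\section{Proof of the encoding theorem}\label{sec:encoding}

\subsection{Open chains and finite clouds}

Consider \eqref{toda} on the sites $-m_-<k\le m_+$, with $a_{-m_-}=a_{m_+}=0$. Let $\la_i$ be the eigenvalues of $L$. Let $w_i$ be the squared first component of the $i$-th unit eigenvector, multiplied by $\exp(-q_{1-m_-})$. We use three classical facts.
\begin{itemize}
\item The map $(q,b)\mapsto\{(\la_i,w_i)\}$ is a bijection onto the unordered families with distinct $\la_i$ and positive $w_i$. It sends Lebesgue measure to a multiple of $\prod_i\diff\la_i\diff w_i/w_i$. This is the Jacobian of \cite{DE}, with the total mass added as a variable.
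\item The eigenvalues are constant in time, and $w_i(s)=w_ie^{-s\la_i}$ \cite{Mos}.
\item For a set $S$ of indices let $\Delta(S)=\prod_{\{i,j\}\subset S}|\la_i-\la_j|$ and $B_s(S)=\Delta(S)^2\prod_{i\in S}w_i(s)$. Heine's formula for Hankel determinants reads
\begin{equation}\label{heine}
F_k(s):=\sum_{|S|=m_-+k}B_s(S)=\exp\Big(-\sum_{l\le k}q_l(s)\Big).
\end{equation}
In the orthogonal polynomial ensemble $B_s/F_k(s)$, the index $i$ belongs to $S$ with probability $\sum_{l\le k}\rho_l(s)(\{\la_i\})$.
\end{itemize}
Fix any set $S$ with $m_-$ elements and define a cloud by
\begin{equation}\label{tocloud}
\sigma_i=\begin{cases}-1&i\in S,\\+1&i\notin S,\end{cases}\qquad y_i=-\log w_i-2\sum_{j\in S\setminus\{i\}}\log|\la_i-\la_j| .
\end{equation}
Every finite cloud arises in this way.

\begin{lem}\label{lem:finite}
The positions and heights \eqref{cloudobs} of the cloud \eqref{tocloud} are those of the open chain. Moreover, for $-m_-<k<m_+$,
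\begin{equation}\label{variance}
e^{q_k(s)-q_{k+1}(s)}=\frac{\tau_{k-1}(s)\tau_{k+1}(s)}{\tau_k(s)^2}=\operatorname{Var}_{\mathbf P_{k,s}}\Big(\sum_{i\in A}\sigma_i\la_i\Big).
\end{equation}
\end{lem}

\proof The function $\log B_s$ is a quadratic polynomial in the indicator of its argument. The indicator of the symmetric difference $S\triangle A$ is $\mathbf 1_S+\sigma\mathbf 1_A$. Expanding gives
\begin{equation}\label{particlehole}
B_s(S\triangle A)=B_s(S)\,W_s(A).
\end{equation}
Hence $F_k(s)=B_s(S)\tau_k(s)$, and \eqref{heine} gives the positions. It also follows that
\[
\sum_{l\le k}\rho_l(s)=\sum_{i\in S}\delta_{\la_i}+M_k(s).
\]
By the conservation laws, $H_k(s)=\sum_{l\le k}\rho_l(s)-\sum_{l\le0}\rho_l(0)$, which gives the heights. Finally, the variance in \eqref{variance} equals $\partial_s^2\log\tau_k=-\sum_{l\le k}\dot b_l=a_k^2$. \qed

\subsection{A tent-shaped pressure}

Take $m_-=m_+=m$ and $\alpha=P/m$. Let the coefficients be independent and distributed as in Section \ref{sec:random}, except that $a_k^2$ has shape $P_k=\alpha(m-|k|)$. Give the common translation of the positions Lebesgue measure. The resulting measure in the variables $(q,b)$ has density proportional to
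\[
e^{-\frac\beta2\operatorname{tr}L^2}\exp\Big(-\sum_kP_k(q_{k+1}-q_k)\Big)=e^{-\frac\beta2\operatorname{tr}L^2}\exp\Big(\alpha\sum_{k\le0}q_k-\alpha\sum_{k\ge1}q_k\Big).
\]
By \eqref{heine}, the last factor is $F_m(0)^\alpha F_0(0)^{-2\alpha}$.

In \eqref{tocloud} we choose for $S$ the maximizer of $B_0$ among the sets with $m$ elements. It is almost surely unique. By \eqref{particlehole}, a set $S$ is a maximizer exactly when its cloud belongs to $G$. From \eqref{tocloud} we find
\[
\frac{F_m(0)}{B_0(S)^2}=\Delta(S)^2\Delta(S^c)^2\prod_ie^{-\sigma_iy_i},\qquad F_0(0)=B_0(S)\,\tau_0(0).
\]
For fixed $S$ and fixed eigenvalues, $\diff w_i/w_i$ becomes $\diff y_i$. The cloud therefore has density proportional to
\begin{equation}\label{twogases}
\mathbf 1_G\,\tau_0(0)^{-2\alpha}\cdot\Delta(S)^{2\alpha}\Delta(S^c)^{2\alpha}\prod_ie^{-\beta\la_i^2/2}\prod_ie^{-\alpha\sigma_iy_i}.
\end{equation}
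Apart from the first two factors, this describes two independent copies of the log-gas \eqref{gas} with independent weights.

Order the points of each sign by increasing $\sigma_iy_i$. The last product in \eqref{twogases} gives the smallest value $u$ of each sign the weight $e^{-Pu}$. It makes the successive increments independent and exponential, with rates $P(1-i/m)$, $1\le i<m$. A translation of the positions is a translation of the $y_i$, and we factor it out by centring the gap. The observables of the open chain thus have the same law as those of a cloud distributed according to the normalization of
\begin{equation}\label{finitelaw}
\mathbf 1_G\,\tau_0(0)^{-2P/m}\int_\R\Q_\ell^m\,e^{-P\ell}\diff\ell .
\end{equation}
Here $\Q_\ell^m$ is defined by \eqref{Qell} with $i\le m$, with the increments just described, and with $(\la_i^+)$ and $(\la_i^-)$ two independent copies of \eqref{gas}.

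\subsection{The limit on the spectral side}

We assume $k\ge0$ in the determinant formulas. For $k<0$, the roles of the two signs are exchanged. Let $A$ have charge $k$, and let $A_\pm$ be its points of sign $\pm1$. The Cauchy--Vandermonde formula states that
\begin{equation}\label{cauchy}
\prod_{\{i,j\}\subset A}|\la_i-\la_j|^{\sigma_i\sigma_j}=\Big|\det\Big[\Big(\frac1{\la_i-\la_j}\Big)_{j\in A_-}\ \Big|\ \big(\la_i^l\big)_{0\le l<k}\Big]_{i\in A_+}\Big| .
\end{equation}
Form the same matrix with all points of the cloud, and multiply the row or column of each point $i$ by $e^{-\sigma_i(y_i+s\la_i)/2}$. Call the result $\mathsf C$, and let $\mathsf C_i$ be the row or column of $i$. Each $W_s(A)$ is a squared minor of $\mathsf C$. By the Cauchy--Binet formula and Hadamard's inequality, the squared minors with a given set of rows sum to at most the product of the squared norms of these rows. The same holds for columns. With Hilbert--Schmidt norms, we obtain
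\begin{equation}\label{hadamard}
\tau_k(s)\le e^{\|\mathsf C\|^2},\qquad\sum_{\sigma(A)=k,\ A\ni i}W_s(A)\le\|\mathsf C_i\|^2e^{\|\mathsf C\|^2}.
\end{equation}

\begin{lem}\label{lem:sums}
Fix $\ell,k,s$. Under $\Q_\ell$, the sum $\sum_{\sigma(A)=k}W_s(A)\prod_{i\in A}e^{1+|\la_i|}$ is almost surely finite. Consider its part over the sets $A$ that are not contained in the first $J$ points of each sign. As $J\to\infty$ this part tends to $0$ in probability under $\Q_\ell$, and under $\Q_\ell^m$ uniformly in $m$.
\end{lem}

\proof Multiply each $\mathsf C_i$ by $e^{(1+|\la_i|)/2}$, so that \eqref{hadamard} applies to the sum in question. The variables $\la_i^+$ and $\la_j^-$ are independent, and their densities satisfy the upper bound in \eqref{nbounds}. Moreover $\mathbb Ee^{-\xi_i^\pm/4}\le r^{i-1}$ with $r=4P/(4P+1)$. Hence $\mathbb E|\mathsf C_{ij}|^{1/2}\le Cr^{i+j}$, uniformly in $m$. For the $k$ polynomial columns the bound is $Cr^i$. A sum of squares $\sum|z|^2$ is at most $(\sum|z|^{1/2})^4$. So $\|\mathsf C\|$ is tight, and the sum of $\|\mathsf C_i\|^2$ over the points of rank greater than $J$ tends to $0$ in probability, uniformly in $m$. We conclude by \eqref{hadamard}. \qed

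The log-gas \eqref{gas} is exchangeable and its empirical measure converges to $n/P$. So its first $J$ coordinates converge in law to independent variables with density $n/P$. Consequently, the first $J$ points of each sign under $\Q_\ell^m$ converge in law to those under $\Q_\ell$. By Lemma \ref{lem:sums}, any finite collection of the variables
\[
\tau_k(s),\qquad\int f\diff M_k(s)\quad(f\text{ bounded and continuous}),\qquad\max_{\sigma(A)=0,\ A\ne\emptyset}W_0(A)
\]
converges jointly in law. The last variable is strictly decreasing in $\ell$ when the $\xi_i^\pm$ and $\la_i^\pm$ are fixed. For almost every $\ell$ it is therefore $\Q_\ell$-almost surely different from $1$, and $\mathbf 1_G$ passes to the limit. The factor $\tau_0(0)^{-2P/m}$ is at most $1$ and tends to $1$ in probability.

The bound \eqref{Gtail} holds for $\Q_\ell^m$ uniformly in $m$, so dominated convergence applies to the integral over $\ell$ in \eqref{finitelaw}. The limit has finite mass by \eqref{Gtail}. It has positive mass because $\Q_\ell(G)\to1$ as $\ell\to+\infty$, by \eqref{hadamard}. Thus the observables of the open chain, with the heights tested against bounded continuous functions, converge in law to those of the cloud in Theorem \ref{thm:encoding}.

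\subsection{The limit on the coefficient side}

For $|k|\le m/2$, the Gamma distributions with shapes $P_k$ and $P$ are at total variation distance $O(|k|/m)$. We can therefore couple the open chain with the infinite lattice so that, with probability tending to $1$, their initial coefficients agree for $|k|\le m^{1/3}$.

Fix $s_0$. With probability tending to $1$, the coefficients of both systems with $|k|\le m^{1/3}$ are bounded by $m^{1/10}$ for $|s|\le s_0$. For the open chain this holds because the norm of $L$ is conserved. For the infinite lattice it was shown in Section \ref{sec:random}. Let $\epsilon_r(s)$ be the largest difference between corresponding coefficients with $|k|\le r$. By \eqref{toda},
\[
\epsilon_r(s)\le Cm^{1/10}\Big|\int_0^s\epsilon_{r+1}(s')\diff s'\Big|,\qquad r+1\le m^{1/3}.
\]
Iterating $J=\lfloor m^{1/3}\rfloor-r$ times gives $\epsilon_r(s)\le2m^{1/10}(Cs_0m^{1/10})^J/J!$, which tends to $0$.

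Each coefficient thus converges in probability, locally uniformly in time. Since $L(s)$ is essentially self-adjoint on finitely supported sequences, convergence of the entries implies strong resolvent convergence. Hence the entries of $f(L(s))$ converge for bounded continuous $f$. By dominated convergence in \eqref{height}, so does $\int f\diff H_k(s)$. The differences $q_{k+1}(s)-q_1(0)$ converge as well. The limits on the two sides have the same law, which proves Theorem \ref{thm:encoding}. \qed

\section{Macroscopic limit of regular clouds}\label{sec:limit}

In this section we prove Theorem \ref{thm:limit}. The weights include the fugacity, and $\mathbf P$, $\mathbf E$ refer to $\mathbf P_{k,s}$. Constants may depend on $K,\pi,x,t$, and $T$ is large. We use two consequences of (R1):
\begin{equation}\label{R1cons}
\sum_ie^{-\bar y_i}\le KT,\qquad\sum_{\bar y_i\le B(1+|\la_i|)}(1+\la_i^2)\le e^{2B}KT\quad\text{for every }B>0.
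\end{equation}
By \eqref{young} with $w=-\log2$, $\pi$ has infinite mass on each half-strip $\{\pm y>0,\ |\la|<1\}$. Hence, for every $B$, there is a $B'$ such that
\begin{equation}\label{box}
\text{more than $BT$ points of each sign satisfy $\bar y_i\le B'$ and $|\la_i|\le1$.}
\end{equation}

\subsection{A priori bounds}

In \eqref{cauchy}, multiply the column of each point $j$ by $e^{-2\bar y_j}$. We have $|\la_i-\la_j|^{-1}\le e^{D_i+\bar y_j}$. By (R2) and \eqref{R1cons}, row $i$ then has $\ell^1$ norm at most
\[
KTe^{D_i}+(1+|\la_i|)^{|k|}\le\exp\big(CT(1+|\la_i|)+2\bar y_i\big).
\]
A determinant is bounded by the product of the $\ell^1$ norms of its rows. Since $4\bar y_i\le|y_i|/2$, every $A$ of charge $k$ or $k\pm1$ satisfies
\begin{equation}\label{Wupper}
W_s(A)\le\prod_{i\in A}\exp\big(CT(1+|\la_i|)-|y_i|/2\big).
\end{equation}
For a lower bound, take for $A$ a set of $|k|$ points with the sign of $k$, chosen as in \eqref{box}. We have
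\begin{equation}\label{loglower}
-\log|\la_i-\la_j|\le\bar y_j+\log^+\big(e^{-\bar y_j}/|\la_i-\la_j|\big).
\end{equation}
With (R2), this gives $\tau_k(s)\ge W_s(A)\ge e^{-CT^2}$.

Let $\Sigma(A)=\sum_{i\in A}(1+|\la_i|+\bar y_i)$. The two bounds yield
\[
\mathbf E\,e^{T\Sigma/4}\le e^{CT^2}\prod_i\Big(1+e^{CT(1+|\la_i|)-|y_i|/4}\Big)\le e^{C'T^2}.
\]
For the last step, the indices with $\bar y_i\le8C(1+|\la_i|)$ contribute $O(T^2)$ to the logarithm of the product, by \eqref{R1cons}. The others contribute at most $\sum_ie^{-|y_i|/8}\le KT$. Consequently, for some $C_0$,
\begin{equation}\label{Sigma}
\mathbf P(\Sigma>C_0T)\le e^{-T^2},\qquad\mathbf E\,\Sigma^4\le CT^4 .
\end{equation}
By \eqref{Wupper}, all sums in \eqref{variance} converge absolutely. That identity therefore extends from finite subclouds to the whole cloud, and gives
\begin{equation}\label{abound}
e^{q_k(s)-q_{k+1}(s)}\le\mathbf E\,\Sigma^2\le CT^2 .
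\end{equation}

\subsection{Adding and removing one point}

Given $A$, call the index $i$ \emph{occupied} if $\sigma_i=1$ and $i\in A$, or if $\sigma_i=-1$ and $i\notin A$. Otherwise call it \emph{empty}. Set
\[
X_i(A)=q_{k+1}(s)-s\la_i+2\sum_{j\in A\setminus\{i\}}\sigma_j\log|\la_i-\la_j| .
\]
The set $A\triangle\{i\}$ has charge $k-1$ if $i$ is occupied, and $k+1$ if $i$ is empty. By \eqref{weight},
\[
\frac{W_s(A\triangle\{i\})}{W_s(A)}\ge\begin{cases}\exp\big(y_i-X_i+q_{k+1}(s)-h\big)&\text{if $i$ is occupied},\\ \exp\big(X_i-y_i-q_{k+1}(s)-h\big)&\text{if $i$ is empty}.\end{cases}
\]
The map $A\mapsto A\triangle\{i\}$ is injective. Summing over $A$ and using \eqref{cloudobs} and \eqref{abound}, we get
\[
\mathbf E\big[e^{y_i-X_i};\ i\text{ occupied}\big]\le e^{h+q_k(s)-q_{k+1}(s)}\le CT^3,\qquad\mathbf E\big[e^{X_i-y_i};\ i\text{ empty}\big]\le e^h\le T .
\]
Call $A$ \emph{typical} if $\Sigma(A)\le C_0T$ and, for every $i$,
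\begin{equation}\label{typical}
\begin{aligned}
y_i&\le X_i+\sqrt T+\bar y_i&&\text{if $i$ is occupied},\\
y_i&\ge X_i-\sqrt T-\bar y_i&&\text{if $i$ is empty}.
\end{aligned}
\end{equation}
By Markov's inequality, \eqref{R1cons} and \eqref{Sigma}, the set $A$ is atypical with probability at most $CT^4e^{-\sqrt T}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{atypical}
\mathbf E\big[\Sigma^2;\ A\text{ atypical}\big]\to0 .
\end{equation}

Let $A$ be typical. By \eqref{loglower}, (R2) and the bound $\log|\la_i-\la_j|\le\log(1+|\la_i|)+|\la_j|$, every index $i$ satisfies
\begin{equation}\label{Xbound}
|X_i-q_{k+1}(s)+s\la_i|\le CT\log(2+|\la_i|)+4\bar y_i .
\end{equation}
Since $|A|\le C_0T$, \eqref{box} provides a point of each sign outside $A$, with $\bar y_i$ and $\la_i$ bounded. One of them is occupied and the other is empty. Applying \eqref{typical} and \eqref{Xbound} to these two points gives $|q_{k+1}(s)|\le CT$.

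If $i\in A$, then \eqref{typical} says that $|y_i|\le\sigma_iX_i+\sqrt T+\bar y_i$. Hence
\begin{equation}\label{cone}
\bar y_i\le C_1(1+|\la_i|)\qquad\text{for all }i\in A .
\end{equation}
Together with \eqref{atypical}, this proves (b).

If $i\notin A$, then \eqref{typical} says that $|y_i|\ge\sigma_iX_i-\sqrt T-\bar y_i$. For an index as in (c), \eqref{Xbound} shows that $\sigma_iX_i/T\to+\infty$, uniformly over typical sets. This index therefore belongs to every typical set, which proves (c).

\subsection{Identification of the limit}

Choose any typical set $A$ for each $T$. Let $\pi_T^o$ be the part of $\pi_T$ carried by the occupied points. From any subsequence we can extract a further one along which $q_{k+1}(s)/T\to d$ and $\pi_T^o\to\pi^o\le\pi$ vaguely. The measure
\[
\eta_T=\frac1T\sum_{i\in A}\sigma_i\delta_{\la_i}
\]
is the $\la$-marginal of $\pi_T^o-\mathbf 1_{\{y<0\}}\pi_T$. By \eqref{cone} and \eqref{R1cons}, it converges in $\M$ to
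\begin{equation}\label{nulimit}
\nu(\la)=\int\big(\pi^o-\mathbf 1_{\{y<0\}}\pi\big)(y,\la)\diff y .
\end{equation}
Moreover $|\nu|\le\bar\nu$, where $\bar\nu(\la)=\int_{|y|\le C_1(1+|\la|)}\pi(y,\la)\diff y$. Jensen's inequality gives
\[
\K\big(\bar\nu\,\big|\,2C_1(1+|\la|)n\big)\le\HH(\pi).
\]
By \eqref{nbounds} and \eqref{young}, $\bar\nu$ belongs to $\D$, and so does $\nu$.

Let $X=d-t\la+2U\nu$. Define $X^{(p)}$ in the same way, with the kernel $\log\max(|\la-\la'|,\delta_p)$ in place of $\log|\la-\la'|$. This kernel is Lipschitz, so the corresponding potentials of $\eta_T$ converge locally uniformly. The two kernels differ by $\log^+(\delta_p/|\la-\la'|)$.

Fix a bounded open set $O\subset\R^2$. For $p$ large, $\Omega_p$ contains $A$ and all indices with $(y_i/T,\la_i)\in O$. By (R3), all but at most $T/p$ of the latter satisfy
\[
\big|X_i/T-X^{(p)}(\la_i)\big|\le2/p+o(1).
\]
Since $X^{(p)}$ is continuous, \eqref{typical} and vague convergence give
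\[
\pi^o\big(O\cap\{y>X^{(p)}(\la)+3/p\}\big)\le\frac1p,\qquad(\pi-\pi^o)\big(O\cap\{y<X^{(p)}(\la)-3/p\}\big)\le\frac1p .
\]
As $p\to\infty$, $X^{(p)}\to X$ pointwise. By Fatou's lemma, $\pi^o$ vanishes above the graph of $X$, and $\pi-\pi^o$ vanishes below it. The graph itself is $\pi$-null. Hence $\pi^o=\mathbf 1_{\{y<X(\la)\}}\pi$, and \eqref{nulimit} becomes the first equation of \eqref{fixed}. The second holds because $\eta_T$ has mass $k/T$.

By Lemma \ref{lem:unique}, the limit $\nu$ depends neither on the subsequence nor on the chosen sets. So $\|\eta_T-\nu\|\to0$ uniformly over typical sets. Since $M_k(s)/T=\mathbf E\,\eta_T$, \eqref{atypical} gives $M_k(s)/T\to\nu$. This proves (a) and completes the proof of Theorem \ref{thm:limit}. \qed

\appendix
\section{Appendix: Preliminaries on large deviations}

A family $(Z_T)$ with values in a metric space satisfies the LDP with speed $T$ and good rate function $\mathcal J\ge0$ if the sets $\{\mathcal J\le\gamma\}$ are compact and, for $F$ closed and $O$ open,
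\[
\limsup_{T\to\infty}\frac1T\log\PP(Z_T\in F)\le-\inf_F\mathcal J,\qquad\liminf_{T\to\infty}\frac1T\log\PP(Z_T\in O)\ge-\inf_O\mathcal J .
\]
The rate function is unique, and LDPs with good rate functions pass to continuous images \cite[Sections 4.1 and 4.2]{DZ}.

With $\Lambda(\psi)=\iint(e^\psi-1)n\diff y\diff\la$, the Laplace functional of the Poisson process is
\begin{equation}\label{laplace}
\mathbb E_\Pi\,e^{T\pi_T(\psi)}=e^{T\Lambda(\psi)}.
\end{equation}
For $f,g\ge0$ and $w\in\R$, Young's inequality reads
\begin{equation}\label{young}
fw-g(e^w-1)\le f\log(f/g)-f+g .
\end{equation}
For a nonnegative Radon measure $\pi$ on $\R^2$, the corresponding duality formula is
\begin{equation}\label{dual}
\sup_{\varphi\in C_c(\R^2)}\big(\pi(\varphi)-\Lambda(\varphi)\big)=\HH(\pi),
\end{equation}
where $\HH(\pi)=\infty$ if $\pi$ has no density. The relative entropy of two Poisson laws with intensities $f$ and $g$ is $\K(f\,|\,g)$. Finally, for two probability measures $\widetilde\Pi,\Pi$ and any event $E$,
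\begin{equation}\label{entineq}
\widetilde\Pi(E)\log\frac1{\Pi(E)}\le\operatorname{Ent}(\widetilde\Pi\,|\,\Pi)+\log2 .
\end{equation}

\end{document}
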